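\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Cy}{\mathbf{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Analytic regularity of stationary free boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical points of energies made of a Dirichlet integral and the area of a free boundary, in any dimension, assuming neither minimality nor stability. We prove that the free boundary is analytic outside a closed set of $\Hm^{n-1}$-measure zero. No further hypothesis is needed for Dirichlet or transmission conditions on the free boundary. For the Mumford--Shah functional we assume that the Dirichlet energy in balls of radius $r$ is $O(r^{n-1})$.
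\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega\subset\R^n$ is bounded and open, and $n\geq2$. For a set $A\subset\Omega$ of finite perimeter and a function $u\in H^1(\Omega)$ vanishing a.e.\ in $A$, put
\begin{equation}\label{energy}
J(A,u)=\int_\Omega|\nabla u|^2+\Hm^{n-1}(\partial^*A\cap\Omega).
\end{equation}
We normalize $A$ so that $\partial A\cap\Omega=\overline{\partial^*A}\cap\Omega$. With $\nu$ the unit normal of the free boundary, we write
\[
T_u=|\nabla u|^2\,\mathrm{Id}-2\nabla u\otimes\nabla u,\qquad \Pi=\mathrm{Id}-\nu\otimes\nu .
\]
We call $(A,u)$ \emph{stationary} if
\begin{equation}\label{outer}
\int_\Omega\nabla u\cdot\nabla v=0
\end{equation}
for all compactly supported $v\in H^1(\Omega)$ vanishing a.e.\ in $A$, and if for some constant $\lambda$ and all $X\in C^1_c(\Omega,\R^n)$,
\begin{equation}\label{inner}
\int_\Omega T_u:\nabla X+\int_{\partial^*A}\Pi:\nabla X\,d\Hm^{n-1}=\lambda\int_A\dv X .
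\end{equation}
These are the Euler--Lagrange equations for variations of $u$ and of the domain, and $\lambda$ is the multiplier of a volume constraint. Our first result is that they alone force regularity.

\begin{theorem}\label{mainD}
Let $(A,u)$ be stationary. Then $\partial A$ is an analytic hypersurface in a neighborhood of every point of $\partial^*A\cap\Omega$, and
\[
\Hm^{n-1}\big((\partial A\setminus\partial^*A)\cap\Omega\big)=0 .
\]
\end{theorem}

The energy \eqref{energy} is a special case of the one studied by Jiang and Lin \cite{JL}. For nonnegative minimizers, Jiang \cite{J} proved analyticity outside a set of dimension $n-8$, and the sign condition was removed for $n\leq7$ in \cite{JLS}. Stationary pairs can have larger singular sets, as $A=\{x_1x_2>0\}$, $u=0$ shows. Our proof also allows a second function living in $A$, as in the two-phase problem of Athanasopoulos, Caffarelli, Kenig and Salsa \cite{ACKS}.

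The same method treats the two other classical conditions on a free boundary. For the transmission condition, let $a=a_1$ in $A$ and $a=a_2$ in $\Omega\setminus A$, where $a_1,a_2$ are any positive constants.

\begin{theorem}\label{mainT}
Let $A$ have finite perimeter in $\Omega$ and let $u\in H^1(\Omega)$ solve $\dv(a\nabla u)=0$. Suppose that \eqref{inner} holds with $aT_u$, or with $-aT_u$, in place of $T_u$. Then the conclusion of Theorem \ref{mainD} holds.
\end{theorem}

The first sign corresponds to the optimal design problem of Ambrosio and Buttazzo \cite{AB} and Lin \cite{Lin}. Partial regularity of its minimizers was proved in \cite{Lin} and refined in \cite{DF,FJ}. The second sign corresponds to dielectric drops in an electric field.

The Neumann condition leads to the Mumford--Shah functional
\[
\int_\Omega|\nabla u|^2+\Hm^{n-1}(J_u),\qquad u\in SBV(\Omega),
\]
where $J_u$ is the jump set. This is the hardest case.

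\begin{theorem}\label{mainN}
Let $u\in SBV(\Omega)$ be a critical point of the Mumford--Shah functional with finite energy. That is, \eqref{outer} holds for all compactly supported $v\in SBV(\Omega)$ with $\nabla v\in L^2$ and $\Hm^{n-1}(J_v\setminus J_u)=0$, and \eqref{inner} holds with $\lambda=0$ and $J_u$ in place of $\partial^*A$. Assume that, for some finite $\Lambda$,
\begin{equation}\label{morrey}
\int_{B_r(x)}|\nabla u|^2\leq\Lambda r^{n-1}\qquad\text{whenever }B_r(x)\subset\Omega .
\end{equation}
Then:
\begin{enumerate}
\item $\Hm^{n-1}(J_u\cap B_r(x))\geq c(n,\Lambda)\,r^{n-1}>0$ if $x\in\overline{J_u}$ and $B_r(x)\subset\Omega$;
\item $\Hm^{n-1}\big((\overline{J_u}\setminus J_u)\cap\Omega\big)=0$;
\item $\overline{J_u}\cap\Omega$ is an analytic hypersurface outside a relatively closed set of $\Hm^{n-1}$-measure zero.
\end{enumerate}
\end{theorem}

For minimizers, (1) and (2) are the theorem of De Giorgi, Carriero and Leaci \cite{DCL}. Part (3) is due to Ambrosio, Fusco and Pallara \cite{AFP97}, with analyticity by Koch, Leoni and Morini \cite{KLM}. Planar minimizers have recently been described completely \cite{Dea,OAI}. A minimizer satisfies \eqref{morrey}, as one sees by making $u$ constant in a ball. Theorem \ref{mainN} says that partial regularity needs no other comparison. The bound \eqref{morrey} is scale invariant and allows crack fronts, and $\Lambda$ need not be small. We have not been able to remove it. It enters only through Lemma \ref{tail} and Corollary \ref{area}.

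Non-minimizing solutions arise naturally. Numerical schemes for the phase field approximation produce critical points rather than minimizers, see \cite{BMR}, where the above notion of critical point is discussed; examples in $\R^3$ are given in \cite{LM}. Analyticity of stationary free boundaries is known when they are assumed to be $C^2$ \cite{KLM}, and weak solutions of the planar water wave problem with surface tension were studied in \cite{WZ}. We know of no earlier partial regularity theorem for stationary solutions of these three problems in dimension $n\geq3$. Our results stand to the theory of minimizers as Allard's theorem \cite{All72} stands to De Giorgi's.

The proof rests on the stress tensor $S=T_u\,dx+\Pi\,\Hm^{n-1}\res K$, where $K$ is the free boundary. Up to the term with $\lambda$ it is divergence free, and for orthonormal vectors $\xi,\zeta$,
\begin{equation}\label{twopos}
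T_u:(\xi\otimes\xi+\zeta\otimes\zeta)\geq0,\qquad \Pi:(\xi\otimes\xi+\zeta\otimes\zeta)\geq1 .
\end{equation}
On the other hand, divergence free measures that concentrate on sets of small area have a blow-up of rank at most $n-2$. Taking $\xi,\zeta$ in its kernel, we find that the area of $K$ cannot take part in such a concentration. This replaces the isoperimetric comparison used for minimizers. Near a flat piece of $K$ we subtract a null Lagrangian from $S$ and apply the same argument to the excess area.

The link between concentration and low rank goes back to Allard's strong constancy lemma \cite{All86} and to De Philippis and Rindler \cite{DR}. Our Proposition \ref{zoom} is a variant of recent results of Gennaioli and Rindler \cite{GR} and of \cite{DGPR,FT}; we prove the form we need. The work closest in spirit is the regularity theorem of De Rosa, Firester and Tsiamis \cite{DFT} for anisotropic varifolds, in which the first variation is bounded and there is no bulk term. The use of the eigenvalues of $T_u$ to restrict concentration is familiar from \cite{AS}.

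Section \ref{prelim} sets up a common framework and collects estimates for $u$. Section \ref{conc} contains the blow-up of concentrations, which gives the mass ratio lower bound in Section \ref{lower} and the decay of the excess in Section \ref{excess}. The three theorems are proved in Section \ref{analytic}.

\section{Preliminaries}\label{prelim}

We write $\Hm=\Hm^{n-1}$ and $x=(x',x_n)$. Balls in $\R^{n-1}$ are denoted by $B'_r$, and $\omega_{n-1}=|B_1'|$. We use \cite{AFP} for standard facts on $BV$ functions, and pass to subsequences without comment.

By a \emph{solution} in $\Omega$ we mean a function $u$ with $\nabla u\in L^2(\Omega)$ and a rectifiable set $K\subset\Omega$ with $\Hm(K)<\infty$, together with a function $f$, a matrix field $R$ and a number $\kappa>0$ with $f^2+|R|\leq\kappa$, such that
\begin{equation}\label{stress}
S=(T+R)\,dx+\Pi\,\Hm\res K\quad\text{satisfies}\quad\int\nabla X:dS=0
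\end{equation}
for all $X\in C^1_c(\Omega,\R^n)$, and one of the following holds.
\begin{enumerate}
\item[(D)] $K=\partial^*A\cap\Omega$, $T=T_u$, $f=0$ and $u=u_1+u_2$. Here $u_1\in H^1(\Omega)$ vanishes a.e.\ in $A$ and satisfies \eqref{outer}, and $u_2$ has the same properties with $\Omega\setminus A$ in place of $A$.
\item[(T)] $K=\partial^*A\cap\Omega$, $T=\pm aT_u$, $u\in H^1(\Omega)$ and $-\dv(a\nabla u)=f$.
\item[(N)] $K=J_u$, $T=T_u$, $u\in SBV(\Omega)$ satisfies \eqref{morrey}, and $\int\nabla u\cdot\nabla v=\int fv$ for all $v$ as in Theorem \ref{mainN}.
\end{enumerate}
The volume constraint corresponds to $R=-\lambda\chi_A\mathrm{Id}$. Any bounded force, such as gravity, can be included too, since it is the divergence of a bounded matrix field.

Unless stated otherwise, constants depend only on $n$ and on $a_1,a_2$ or $\Lambda$. For $r\leq1$, the function $r^{-1/2}u(x+r\,\cdot)$ and the set $(K-x)/r$ form a solution of the same kind, with $\kappa r$ in place of $\kappa$.

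Let $\overline K$ be the closure of $K$ in $\Omega$. If $B_r(x)\subset\Omega$ and $\Hm(K\cap B_r(x))=0$, then $u\in H^1(B_r(x))$ and $|\Delta u|\leq C\sqrt\kappa$ there. Hence $K\cap B_r(x)=\emptyset$ and
\begin{equation}\label{grad}
\sup_{B_{r/2}(x)}|\nabla u|^2\leq Cr^{-n}\int_{B_r(x)}|\nabla u|^2+C\kappa r^2 .
\end{equation}
In case (D) we may test \eqref{outer} with $\varphi g(u_i)$, where $\varphi\in C^1_c(\Omega)$, $g$ is Lipschitz and $g(0)=0$. It follows that $|u_i|$ is subharmonic and $\dv(u_i\nabla u_i)=|\nabla u_i|^2$.

\begin{lemma}\label{compact}
Let $U\subset\R^k$ be a ball or a cube, and let $v_j\in BV(U)$ have mean zero or median zero. Suppose $Dv_j=g_j\,dx+\varrho_j$, with $g_j$ bounded in $L^2$ and $|\varrho_j|(U)\to0$. Then, along a subsequence, $v_j\to v$ in $L^1$ and $g_j\rightharpoonup\nabla v$ in $L^2$ for some $v\in H^1(U)$. If $b_j>0$ and $b_j|\varrho_j|(U)\to0$, then the functions $\min\{|v_j|,b_j\}^2$ are equi-integrable.
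\end{lemma}

\begin{proof}
The first claim is compactness in $BV$. Put $I\varrho(x)=\int_U|x-y|^{1-k}d|\varrho|(y)$. By \cite[Lemma 7.16]{GT} and approximation, $|v_j|\leq CIg_j+CI\varrho_j$ a.e. By \cite[Lemma 7.12]{GT}, $Ig_j$ is bounded in $L^p$ for some $p>2$. Finally, $\int_U\min\{I\varrho_j,b_j\}^2\leq Cb_j|\varrho_j|(U)\to0$.
\end{proof}

\begin{lemma}\label{tail}
In case (N), let $U_0\subset\subset U\subset\Omega$ be open, let $t>0$, and let $w\in SBV(U)$ satisfy $|\nabla w|\leq|\nabla u|$. Let $w^+$ be the larger trace of $w$ on $J_w$. Then, with $C$ depending also on $U_0$ and $U$,
\begin{multline*}
\int_{U_0\cap\{w\geq2t\}}|\nabla u|^2\leq C\,|\{w>t\}|+\frac Ct\,|\{w>t\}|^{1/2}\|\nabla u\|_{L^2(U)}\\
+C\,\Hm\big(J_w\cap\{w^+>t\}\big).
\end{multline*}
\end{lemma}

\begin{proof}
By the theorem of Meyers and Ziemer \cite{MZ}, if $g\geq0$ and $\int_{B_r(x)}g\leq r^{n-1}$ for all balls, then $\int|v|g\leq C(n)|Dv|(\R^n)$ for all compactly supported $v\in BV(\R^n)$. By \eqref{morrey}, this applies to a fixed multiple of $\chi_{U_0}|\nabla u|^2$. Take $v=\varphi\min\{1,\max\{w/t-1,0\}\}$, where $\varphi\in C^1_c(U)$ equals $1$ on $U_0$.
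\end{proof}

We now prove the decay of the Dirichlet energy. For (T) with $f=0$ this is contained in \cite{FJ}.

\begin{lemma}\label{bulk}
Consider a sequence of solutions in $B_1$ with $\int_{B_1}|\nabla u_j|^2+\kappa_j\leq\e_j$. Assume one of the following:
\begin{enumerate}
\item[(i)] the case is (D) or (T), and $A_j$ converges in $L^1(B_1)$ to a half ball;
\item[(ii)] the case is (T) or (N), $\e_j$ is bounded, and $m_j:=\Hm(K_j\cap B_{3/4})=o(\e_j)$.
\end{enumerate}
Then for each $\rho\leq1/8$,
\begin{equation}\label{bulkdecay}
\int_{B_\rho}|\nabla u_j|^2\leq C\rho^n\e_j+o(\e_j).
\end{equation}
\end{lemma}

\begin{proof}
In case (D), each of the two parts of $u_j/\sqrt{\e_j}$ is bounded in $H^1(B_1)$ by Poincar\'e's inequality. If $v$ is its $L^2$ limit, then $|v|$ is subharmonic and vanishes on a half ball, so $|v|\leq C|x|$ in $B_{1/2}$. Caccioppoli's inequality in $B_{2\rho}$ gives \eqref{bulkdecay}.

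In case (T), after subtracting constants, $u_j/\sqrt{\e_j}$ converges in $L^2$ to a function $v$ with $\|v\|_{H^1}\leq C$ and $|\dv(a\nabla v)|\leq1$ in $B_{3/4}$. Here $a$ is constant on each side of a hyperplane through $0$. By reflection, $|\nabla v|\leq C$ in $B_{1/2}$, and we use Caccioppoli's inequality again.

In case (N), we may assume that $u_j$ has median zero in $B_{3/4}$. Choose $t_j\to\infty$ with $t_j^2m_j=o(\e_j)$, and set
\[
v_j=\e_j^{-1/2}\max\{-2t_j,\min\{u_j,2t_j\}\}.
\]
The jump part of $Dv_j$ in $B_{3/4}$ has mass at most $4t_jm_j/\sqrt{\e_j}$. Lemma \ref{compact}, with $b_j=2t_j/\sqrt{\e_j}$, gives $v_j\to v$ and $\nabla v_j\rightharpoonup\nabla v$ in $L^2(B_{3/4})$. In particular $|\{|u_j|>t_j\}\cap B_{3/4}|\leq C\e_j/t_j^2$. Lemma \ref{tail} with $w=|u_j|$ now shows that
\[
\e_j^{-1/2}\nabla u_j-\nabla v_j\to0\quad\text{in }L^2(B_{1/2}).
\]
Let $f_\infty$ be the weak$^*$ limit of $f_j/\sqrt{\e_j}$, so $|f_\infty|\leq1$, and let $\varphi\in C^1_c(B_{1/2})$. Testing the equation with $\varphi$ gives $-\Delta v=f_\infty$. Testing with $\varphi v_j$ gives
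\[
\e_j^{-1}\int\varphi|\nabla u_j|^2\to\int f_\infty\varphi v-\int v\nabla v\cdot\nabla\varphi=\int\varphi|\nabla v|^2 .
\]
Since $|\nabla v|\leq C$ in $B_{1/4}$, \eqref{bulkdecay} follows.
\end{proof}

\begin{corollary}\label{reduced}
In cases (D) and (T), $r^{1-n}\int_{B_r(x)}|\nabla u|^2\to0$ as $r\to0$, for every $x\in K$.
\end{corollary}

\begin{proof}
Put $D(r)=r^{1-n}\int_{B_r(x)}|\nabla u|^2+\kappa r$. The blow-up of $A$ at $x$ is a half space. So Lemma \ref{bulk}(i) gives $D(\rho r)\leq D(r)/2$ for a fixed small $\rho$ and all small $r$.
\end{proof}

\section{Concentration of the stress tensor}\label{conc}

In this section $Q_0=(0,1)^n$, the divergence of a matrix is taken row by row, and $\Hm_\infty$ is the $(n-1)$-dimensional Hausdorff content.

\begin{proposition}\label{zoom}
Let $U\subset\R^n$ be open and $0<\e_j\to0$. Let $\mu_j$ be positive measures, $\sigma_j$ signed measures and $\Theta_j$ measures with values in $\R^{m\times n}$, all on $U$, such that
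\[
\mu_j(U)\leq M\e_j,\quad|\Theta_j|+|\sigma_j|\leq M\mu_j,\quad\dv\Theta_j=0,\quad\sigma_j^-(U)=o(\e_j).
\]
Suppose there are $c>0$ and Borel sets $Z_j$, in a fixed compact subset of $U$, with
\[
\Hm(Z_j)\to0,\qquad\sigma_j(Z_j)\geq c\,\e_j .
\]
Then along a subsequence there are cubes $Q_j\subset U$, parallel to the axes and of side $r_j\to0$, with
\[
0<\hat\e_j:=r_j^{1-n}\mu_j(Q_j)\to0
\]
and the following properties. Let $\hat\mu_j,\hat\sigma_j,\hat\Theta_j$ be the measures carried from $Q_j$ to $Q_0$ by translation and dilation, and multiplied by $r_j^{1-n}$.
\begin{enumerate}
\item[(a)] There are Borel sets $W_j\subset Q_0$ with $\Hm_\infty(W_j)\to0$ and $\hat\mu_j(Q_0\setminus W_j)=o(\hat\e_j)$.
\item[(b)] There are a positive measure $\mu_0\neq0$ on $Q_0$, a constant $s>0$ and a constant matrix $\Theta_0$ of rank at most $n-2$ such that
\[
\hat\e_j^{-1}(\hat\mu_j,\hat\sigma_j,\hat\Theta_j)\rightharpoonup(\mu_0,\,s\mu_0,\,\Theta_0\mu_0)\quad\text{in }Q_0 .
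\]
\end{enumerate}
\end{proposition}

\begin{proof}
Divide the measures by $M\e_j$, extend them by zero, and drop the index $j$. Then $\mu(\R^n)\leq1$, $\sigma^-(\R^n)\to0$ and $\sigma(Z)\geq c$, with a new $c>0$. Choose integers $N=N_j\to\infty$ so slowly that
\begin{equation}\label{slow}
N^{N+1}\big(\e_j+\Hm(Z)\big)\to0 .
\end{equation}

\emph{Step 1. Stopping cubes.} For $1\leq k\leq N+1$, let $\mathcal B_k$ be the family of balls with $\mu(B_r(y))\geq N^kr^{n-1}$. Put
\[
\rho_k(x)=\sup\big(\{0\}\cup\{2r-|x-y|:B_r(y)\in\mathcal B_k\}\big),\qquad O_k=\{\rho_k>0\}.
\]
The functions $\rho_k$ are $1$-Lipschitz and $\rho_{k+1}\leq\rho_k\leq2N^{-1/(n-1)}$. No ball centered outside $O_{N+1}$ belongs to $\mathcal B_{N+1}$. Hence
\begin{equation}\label{cover}
\mu(Z\setminus O_{N+1})\leq CN^{N+1}\Hm(Z)\to0 .
\end{equation}

Given a translate of the dyadic grid, let $\mathcal Q_k$ be the family of maximal half-open dyadic cubes with $\diam Q\leq\inf_Q\rho_k$. It partitions $O_k$, and each cube of $\mathcal Q_{k+1}$ lies in a cube of $\mathcal Q_k$. For $x\in Q\in\mathcal Q_k$, maximality gives
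\begin{equation}\label{whitney}
\diam Q\leq\rho_k(x)\leq4\diam Q,\qquad\mu\big(B_{3\diam Q}(x)\big)\leq N^k(3\diam Q)^{n-1}.
\end{equation}
The last inequality holds since otherwise $\rho_k(x)\geq6\diam Q$.

Let $tQ$ denote the concentric dilate of $Q$. Put $\eta=c/(36nM)$, and let $V_k$ be the union of the sets $Q\setminus(1-\eta)Q$ over $Q\in\mathcal Q_k$. By \eqref{whitney}, the cube containing a given $x\in O_k$ has one of at most three sizes, which do not depend on the grid. If the grid is translated at random, then $x\in V_k$ with probability at most $3n\eta$. We fix a grid for which $\sum_{k=1}^N\mu(V_k)\leq3n\eta N$.

\emph{Step 2. Choice of the cube.} Let $\theta$ be the density of $(\sigma,\Theta)$ with respect to $\mu$. Let $\theta_k$ equal the $\mu$-average of $\theta$ on each cube of $\mathcal Q_k$, and equal $\theta$ outside $O_k$. This is a martingale bounded by $M$. Therefore the numbers
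\[
d_k=\|\theta_{k+1}-\theta_k\|_{L^2(\mu)}^2+\mu(O_k\setminus O_{k+1})
\]
have sum at most $M^2+1$. So there is $k\leq N$ with $d_k\leq3(M^2+1)/N$ and $\mu(V_k)\leq9n\eta=c/(4M)$. For $Q\in\mathcal Q_k$ put
\[
e(Q)=\int_Q|\theta_{k+1}-\theta_k|\,d\mu+\mu(Q\setminus O_{k+1}).
\]
Then $\sum_Qe(Q)=O(N^{-1/2})$. The cubes of $\mathcal Q_k$ that meet $Z$ lie in $U$ for large $j$. By \eqref{cover}, the sum of $\sigma(Q)$ over them is at least $c-o(1)$, while the sum of $\mu(Q)$ is at most $1$. Hence one of them satisfies
\[
\sigma(Q)-M\mu\big(Q\setminus(1-\eta)Q\big)-N^{1/4}e(Q)>\tfrac c2\,\mu(Q).
\]
This is our cube $Q_j$. Since $|\sigma|\leq M\mu$, we have $\mu(Q)>0$ and
\begin{equation}\label{good}
\sigma(Q)\geq\tfrac c2\mu(Q),\quad\mu\big((1-\eta)Q\big)\geq\tfrac c{2M}\mu(Q),\quad e(Q)\leq MN^{-1/4}\mu(Q).
\end{equation}
By \eqref{whitney} and \eqref{slow}, $\hat\e_j\leq CM\e_jN^N\to0$.

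\emph{Step 3. The children of $Q$.} Call $Q'\in\mathcal Q_{k+1}$ a child if $Q'\subset Q$. For a child $Q'$ and $x\in Q'$, there is $B_r(y)\in\mathcal B_{k+1}$ with $2r-|x-y|>\frac12\diam Q'$. Then $tQ'\subset B_{6tr}(y)$ for $t\geq1$. The ball with center $y$ and radius $N^{1/(n-1)}r$ belongs to $\mathcal B_k$, so
\[
\big(2N^{1/(n-1)}-2\big)r\leq\rho_k(x)\leq4\diam Q .
\]
Thus the children are uniformly small compared with $Q$, and all these balls $B_r(y)$ lie within distance $3\diam Q$ of the center of $Q$. By \eqref{whitney}, any disjoint subfamily of them has $\sum r^{n-1}\leq(3\diam Q)^{n-1}/N$. Vitali's covering lemma gives
\begin{equation}\label{content}
\Hm_\infty\Big(\bigcup_{Q'}tQ'\Big)\leq\frac{C\,(t\diam Q)^{n-1}}N\qquad(t\geq1).
\end{equation}
Together with the bound on $e(Q)$, this proves (a).

Now rescale $Q$ to $Q_0$ and divide the measures by $\mu(Q)$. On $Q$,
\begin{equation}\label{atoms}
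(\sigma,\Theta)-\theta_k\mu=(\theta_{k+1}-\theta_k)\mu+\sum_{Q'}(\theta-\theta_{k+1})\mu\res Q' .
\end{equation}
The first term on the right has total variation $o(1)$. Each term of the sum has integral zero and lives on a small cube, and their total variations have bounded sum. So the right side tends weakly to zero. Since $\theta_k$ is constant on $Q$, this gives the convergence in (b). By \eqref{good}, $s>0$ and $\mu_0\neq0$.

\emph{Step 4. The rank.} Suppose that $\Theta_0$ has rank at least $n-1$. Then there is a matrix $L$ such that $\pi=L\Theta_0\in\R^{(n-1)\times n}$ has orthonormal rows. We regard $\pi$ as a projection onto $\R^{n-1}$. Fix $0\leq\varphi\in C_c^\infty(Q_0)$ with $\int\varphi\,d\mu_0>0$, and put
\[
p=\pi_\#(\varphi\mu),\qquad\Xi=\pi_\#(\varphi L\Theta\pi^{T}),\qquad g=\pi_\#(L\Theta\nabla\varphi).
\]
Then $\dv\Xi=g$ in $\R^{n-1}$, and $g$ has bounded mass. In \eqref{atoms}, replace $\varphi$ on each child by its value at the center. This gives
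\[
\Xi=p\,\mathrm{Id}+b_0+\sum_{Q'}b_{Q'},
\]
where $\|b_0\|\to0$, $\sum\|b_{Q'}\|$ is bounded, and $b_{Q'}$ lives on $\pi(Q')$ and has integral zero. Here $\|\cdot\|$ is the total variation. Finitely many children carry all of $\mu$ except $o(1)$, and we move the other terms into $b_0$. We then mollify everything at a scale much smaller than these children, keeping the notation.

Let $\Phi_0$ be the fundamental solution of the Laplacian in $\R^{n-1}$, and let $\mathcal R=\Delta^{-1}\dv\dv$, a Calder\'on--Zygmund operator. Since all supports are compact,
\begin{equation}\label{repr}
p=\sum_i\partial_i\Phi_0*g_i-\mathcal Rb_0-\sum_{Q'}\mathcal Rb_{Q'} .
\end{equation}
By the weak $(1,1)$ inequality, $\mathcal Rb_0\to0$ in measure. As $b_{Q'}$ has integral zero, for large $t$ the integral of $|\mathcal Rb_{Q'}|$ outside $\pi(tQ')$ is at most $C\|b_{Q'}\|/t$. With \eqref{content}, this shows that $\sum\mathcal Rb_{Q'}\to0$ in measure. Also $p\to0$ in measure, by \eqref{content} and \eqref{good}.

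Hence the first term on the right of \eqref{repr} tends to zero in measure. It is bounded in $L^q_{loc}$ for some $q>1$, so it tends to zero in $L^1_{loc}$. The other two terms tend to zero as distributions, because $\mathcal R^*$ maps test functions to bounded Lipschitz functions. Thus $p\to0$ as a distribution. But the supports of $p$ stay bounded and $\int p\to\int\varphi\,d\mu_0>0$, a contradiction.
\end{proof}

We will apply the proposition to measures built from solutions, with
\begin{equation}\label{dom}
\mu_j\geq(|\nabla u_j|^2+\kappa_j)\,dx .
\end{equation}
The measures $\hat\mu_j,\hat\sigma_j,\hat\Theta_j$ are then built in the same way from the solutions rescaled to $Q_0$. We keep the old names for all rescaled objects except $\hat\e_j$.

\begin{lemma}\label{sign}
Assume \eqref{dom}. Then the rescaled solutions satisfy $\kappa_j=o(\hat\e_j)$, and $\int_{U_0}|\nabla u_j|^2=o(\hat\e_j)$ for every compact $U_0\subset Q_0$ that has a fixed neighborhood missing $K_j$ for large $j$. For orthonormal $\xi,\zeta$, the negative part of
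\[
(T_j+R_j):(\xi\otimes\xi+\zeta\otimes\zeta)
\]
is $o(\hat\e_j)$ in $L^1_{loc}(Q_0)$.
\end{lemma}

\begin{proof}
By (a), $|W_j|\to0$, so $(|\nabla u_j|^2+\kappa_j)/\hat\e_j\to0$ in measure. This gives the first claim, and with \eqref{grad} the second. In cases (D) and (N), the third claim follows from \eqref{twopos}. In case (T), Meyers' estimate \cite{Mey} bounds $\nabla u_j/\sqrt{\hat\e_j}$ in $L^q_{loc}$ for some $q>2$. So $T_j$ itself is $o(\hat\e_j)$ in $L^1_{loc}$.
\end{proof}

\section{Mass ratio lower bound}\label{lower}

For $B_r(x)\subset\Omega$ with $r\leq1$, define
\[
F(x,r)=r^{1-n}\Big(\int_{B_r(x)}|\nabla u|^2+\Hm(K\cap B_r(x))\Big)+\kappa r .
\]

\begin{lemma}\label{small}
In cases (T) and (N) there are $\rho,\e_*\in(0,1)$ such that $F(x,r)\leq\e_*$ implies $F(x,\rho r)\leq\frac12F(x,r)$.
\end{lemma}

\begin{proof}
Take any solutions in $B_1$ with $\e_j=F_j(0,1)\to0$. We claim that $\Hm(K_j\cap B_{3/4})=o(\e_j)$. If not, apply Proposition \ref{zoom} with
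\[
\Theta_j=S_j,\quad\sigma_j=\Hm\res K_j,\quad\mu_j=(|\nabla u_j|^2+\kappa_j)\,dx+\sigma_j,\quad Z_j=K_j\cap B_{3/4}.
\]
The $n\times n$ matrix $\Theta_0$ has orthonormal vectors $\xi,\zeta$ in its kernel. By \eqref{twopos} and Lemma \ref{sign},
\[
0=\Theta_0:(\xi\otimes\xi+\zeta\otimes\zeta)\,\mu_0\geq s\mu_0,
\]
which is impossible. So Lemma \ref{bulk}(ii) applies, and $F_j(0,\rho)\leq C\rho\,\e_j+o(\e_j)$. Fix $\rho\leq1/8$ with $C\rho<1/2$. The lemma follows by contradiction and scaling.
\end{proof}

\begin{theorem}\label{density}
There is $\e_0>0$ such that every solution satisfies $F(x,r)\geq\e_0$ whenever $x\in\overline K$, $B_r(x)\subset\Omega$ and $r\leq1$. Moreover $\Hm(\overline K\setminus K)=0$.
\end{theorem}

\begin{proof}
In cases (T) and (N), suppose $F(x,r)<2^{-n}\e_*$. Then $F(y,r/2)\leq\e_*$ for $y\in B_{r/2}(x)$. By Lemma \ref{small}, $K$ has density zero at all these points. So $\Hm(K\cap B_{r/2}(x))=0$ and $x\notin\overline K$.

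In case (D) we use a monotonicity formula of Weiss type \cite{W}; compare \cite{CSV,WZ}. It suffices to treat $x=0\in K$. Put
\[
D(r)=\int_{B_r}|\nabla u|^2,\qquad m(r)=\Hm(K\cap B_r),\qquad H(r)=\int_{\partial B_r}u^2 .
\]
Since $\dv(u\nabla u)=|\nabla u|^2$, we have $D=\int_{\partial B_r}uu_r$ and $H'=(n-1)H/r+2D$. Radial vector fields in \eqref{stress} give, as distributions in $r$,
\[
(n-2)D+(n-1)m\leq r(D+m)'-2r\int_{\partial B_r}u_r^2+C\kappa r^n .
\]
Therefore $W(r)=r^{1-n}(D+m)-\frac12r^{-n}H$ satisfies
\begin{align*}
r^nW'&=r(D+m)'-(n-1)(D+m)-D+\frac H{2r}\\
&\geq2r\int_{\partial B_r}\Big(u_r-\frac u{2r}\Big)^2-C\kappa r^n .
\end{align*}
For small $r$, each $u_i$ vanishes on a third of $B_r$. The trace and Poincar\'e inequalities and Corollary \ref{reduced} give $H\leq CrD=o(r^n)$. Hence $W(0+)=\omega_{n-1}$, and $\omega_{n-1}\leq W(r)+C\kappa r\leq CF(0,r)$.

In all cases, standard density estimates give $F(x,r)\to0$ as $r\to0$ for $\Hm$-a.e.\ $x\in\Omega\setminus K$. This proves the last claim.
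\end{proof}

The sign of $T$ matters in case (D). For $n\geq3$ and a suitable $c_n$, the charged ball $A=B_\rho$, $u=c_n\sqrt\rho\,(1-(\rho/|x|)^{n-2})^+$ solves the equations with $T=-T_u$. Its total energy tends to zero with $\rho$.

\begin{corollary}\label{area}
In case (N) there is $c>0$ such that $\Hm(K\cap B_r(x))\geq cr^{n-1}$ whenever $x\in\overline K$, $B_r(x)\subset\Omega$ and $r\leq\min\{1,1/\kappa\}$.
\end{corollary}

\begin{proof}
Otherwise there are solutions in $B_1$ with $0\in\overline{K_j}$, $\kappa_j\leq1$ and $\Hm(K_j)\to0$. Lemma \ref{bulk}(ii) with $\e_j=\Lambda+1$ gives $F_j(0,\rho)\leq C\rho+o(1)$. For small $\rho$ this contradicts Theorem \ref{density}.
\end{proof}

\section{Decay of the excess}\label{excess}

We first describe solutions whose free boundary is close to one horizontal sheet. Let $U=U'\times I$, where $U'\subset\R^{n-1}$ is an open ball or cube and $I$ is a bounded open interval. A \emph{column} is a segment $\{x'\}\times I$, and $\pi(x)=x'$. Given a solution in $U$ and a set $E\subset U$ of finite perimeter, let $\partial^*E$ be the reduced boundary inside $U$, with outer normal $\nu=(\nu',\nu_n)$. Put
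\[
\gamma=(1-\nu_n)\,\Hm\res\partial^*E+\Hm\res(K\setminus\partial^*E).
\]
Let $\Gamma$ be the set of points of $\partial^*E$ that have $\nu_n>1/2$ and are the only point of $K\cup\partial^*E$ in their column. Let
\[
Y=(K\cup\partial^*E)\setminus\Gamma .
\]
Define $g:U'\to\R^{n-1}$ by $g(\pi(x))=-\nu'(x)/\nu_n(x)$ for $x\in\Gamma$, and $g=0$ outside $\pi(\Gamma)$.

\begin{lemma}\label{sheet}
For every Borel set $W\subset U'$,
\begin{equation}\label{bad}
\Hm\big(Y\cap(W\times I)\big)\leq10\,\gamma\big(Y\cap(W\times I)\big).
\end{equation}
Moreover, consider solutions in $U$ and sets $E_j$ with
\[
\int_U|\nabla u_j|^2+\kappa_j+\gamma_j(U)=O(\e_j),\qquad\e_j\to0 .
\]
Along a subsequence there are numbers $z_j\to z\in\overline I$ and $h\in H^1(U')$ with mean zero such that:
\begin{enumerate}
\item[(i)] $E_j\to U\cap\{x_n<z\}$ in $L^1$, and each compact subset of $U\setminus\{x_n=z\}$ misses $\overline{K_j}$ for large $j$;
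\item[(ii)] $g_j/\sqrt{\e_j}\rightharpoonup\nabla h$ in $L^2(U')$;
\item[(iii)] for every compact $U_0\subset U$ and every affine function $\ell$ on $\R^{n-1}$,
\[
\limsup_{j\to\infty}\frac1{\e_j}\int_{K_j\cap U_0}\big|x_n-z_j-\sqrt{\e_j}\,\ell(x')\big|^2d\Hm\leq2\int_{\pi(U_0)}|h-\ell|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y^0=(K\setminus\partial^*E)\cup\{x\in\partial^*E:\nu_n\leq1/2\}$. Then $Y^0\subset Y$ and $\Hm\leq2\gamma$ on $Y^0$. In almost every column, $\partial^*E$ has finitely many points, and the signs of $\nu_n$ at them alternate. So such a column contains at most twice as many points of $Y\setminus Y^0$ as of $Y^0$. By the area formula, the measure of $Y\setminus Y^0$ above $W$ is at most four times that of $Y^0$. This proves \eqref{bad}.

By slicing, $\int_{\partial^*E_j}\nu_n\leq|U'|$, so the perimeters of $E_j$ are bounded. Since $\gamma_j(U)\to0$, the characteristic function of the limit set is independent of $x'$ and nonincreasing in $x_n$. This defines $z$. As $\Hm\res K_j\leq-D_n\chi_{E_j}+\gamma_j$, the area of $K_j$ tends to zero on compact subsets of $U\setminus\{x_n=z\}$. Theorem \ref{density} gives (i).

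Let $h_j(x')=\inf I+\int_I\chi_{E_j}(x',t)\,dt$, and let $z_j$ be its mean. Then $z_j\to z$, $h_j(x')=x_n$ for $\Hm$-a.e.\ $x\in\Gamma_j$, and
\[
Dh_j=-\pi_\#(\nu'\,\Hm\res\partial^*E_j)=g_j\,dx'+\varrho_j ,
\]
where $\int|g_j|^2\leq4\gamma_j(U)$ and $|\varrho_j|(U')\leq\Hm(Y_j)=O(\e_j)$. Lemma \ref{compact}, applied to $v_j=(h_j-z_j)/\sqrt{\e_j}$, gives $h$ and (ii).

By (i), $|x_n-z_j|\leq\eta_j$ on $K_j\cap U_0$ for some $\eta_j\to0$. Hence $Y_j$ contributes $o(\e_j)$ to the integral in (iii). On $\pi(\Gamma_j\cap K_j\cap U_0)$ we have $|v_j|\leq b_j:=\eta_j/\sqrt{\e_j}$, so $v_j^2$ is equi-integrable there by Lemma \ref{compact}. The area element of $\Gamma_j$ is at most $2$, and (iii) follows.
\end{proof}

For a unit vector $e$, let $\Cy_r(x,e)$ be the open cylinder with center $x$, axis $e$, radius $r$ and height $2r$. Write $\Cy_r=\Cy_r(0,e_n)$. If $\Cy_r(x,e)\subset\Omega$ and $r\leq1$, its \emph{excess} is
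\[
\Phi(x,r,e)=r^{1-n}\int_{\Cy_r(x,e)}|\nabla u|^2+\Big(\frac{\Hm(K\cap\Cy_r(x,e))}{r^{n-1}}-\omega_{n-1}\Big)^++\kappa r .
\]
For $0<\delta\leq1$, we call the cylinder \emph{$\delta$-flat} if:
\begin{enumerate}
\item[(F1)] $x\in\overline K$, and $\overline K\cap\Cy_r(x,e)$ lies in the slab $|(y-x)\cdot e|\leq r/8$;
\item[(F2)] $\Phi(x,r,e)\leq\delta$;
\item[(F3)] in cases (D) and (T), one of the two parts of the cylinder outside the slab lies in $A$ and the other lies outside $A$, up to null sets; in case (N),
\[
|u(x+re/2)-u(x-re/2)|\geq\sqrt r/\delta .
\]
\end{enumerate}

\begin{lemma}\label{columns}
Let $\Cy_1$ be $\delta$-flat with excess $\Phi$, and let $N(x')$ be the number of points of $K$ in the column above $x'\in B'_1$. Then
\begin{equation}\label{count}
|\{N=0\}|\leq C\delta^2\Phi,\qquad\int_{K\cap\Cy_1}(1-|\nu_n|)\,d\Hm+\int_{B'_1}(N-1)^+\leq C\Phi .
\end{equation}
There is a set $E\subset\Cy_1$ of finite perimeter, containing $\Cy_1\cap\{x_n<-1/4\}$ and disjoint from $\{x_n>1/4\}$, with
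\[
\Hm(\partial^*E\setminus K)\leq C\delta\Phi,\qquad\gamma(\Cy_1)\leq C\Phi .
\]
\end{lemma}

\begin{proof}
In cases (D) and (T), $N\geq1$ a.e., and we take for $E$ either $A$ or its complement.

In case (N), put $c^\pm=u(\pm e_n/2)$. Changing the sign of $u$ if necessary, $V:=c^+-c^-\geq1/\delta$. Let $w=\min\{|u-c^+|,|u-c^-|\}$ and
\[
G(x')=|u(x',\tfrac14)-c^+|+|u(x',-\tfrac14)-c^-|+\int_{-1}^1|\partial_nu(x',t)|\,dt .
\]
By the Poincar\'e and trace inequalities outside the slab, and \eqref{grad}, we have $\int G^2\leq C\Phi$. By the slicing theorem \cite[Theorem 3.108]{AFP}, for almost every $x'$,
\begin{equation}\label{slice}
N(x')\leq1\ \Longrightarrow\ w\text{ and its traces are at most }G(x')\text{ in the column},
\end{equation}
and $N(x')=0$ implies $G(x')\geq V$. This gives the first bound in \eqref{count}. In all cases the second follows from
\[
\Hm(K\cap\Cy_1)-\omega_{n-1}=\int_{K\cap\Cy_1}(1-|\nu_n|)\,d\Hm+\int(N-1)^+-|\{N=0\}| .
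\]

To construct $E$ in case (N), let $\chi$ equal $1$ on $(-\infty,c^-+V/3]$, equal $0$ on $[c^+-V/3,\infty)$, and be affine in between. Define $v=\chi(u)$ for $|x_n|<1/4$, $v=1$ below this layer and $v=0$ above it. By \eqref{count} and \eqref{slice}, $|\{w>V/3\}|\leq C\Phi$. Hence
\[
|Dv|(\Cy_1\setminus K)\leq\frac3V\int_{\{w>V/3\}}|\nabla u|+2\,|\{G>V/3\}|\leq C\delta\Phi .
\]
By the coarea formula, some $E=\{v>t\}$ with $0<t<1$ has $\Hm(\partial^*E\setminus K)\leq C\delta\Phi$.

Finally $\int_{\partial^*E}\nu_n=\omega_{n-1}$ in all cases, so $\gamma(\Cy_1)=\Hm((K\cap\Cy_1)\cup\partial^*E)-\omega_{n-1}\leq C\Phi$.
\end{proof}

\begin{proposition}\label{decay}
There are constants $\tau\in(0,1/32)$, $\delta_0>0$ and $C_0$ with the following property. If $\Cy_r(x,e)$ is $\delta$-flat and $\delta\leq\delta_0$, then
\begin{equation}\label{height}
|(y-x)\cdot e|\leq\tau r/100\qquad\text{for }y\in\overline K\cap\Cy_{r/2}(x,e),
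\end{equation}
and there is a unit vector $\tilde e$ such that $\Cy_{\tau r}(x,\tilde e)$ is $\delta$-flat and
\[
|\tilde e-e|^2\leq C_0\Phi(x,r,e),\qquad\Phi(x,\tau r,\tilde e)\leq\tau^{1/2}\Phi(x,r,e).
\]
\end{proposition}

\begin{proof}
Take any solutions for which $\Cy_1$ is $\delta_j$-flat, with $\delta_j\to0$, and let $\e_j\leq\delta_j$ be the excess. It suffices to prove the conclusions along a subsequence, with $\tau$ and $C_0$ independent of the sequence. Let $E_j$ be given by Lemma \ref{columns}. Lemma \ref{sheet} applies in $\Cy_1$, and $z=0$ because $0\in\overline{K_j}$. In particular \eqref{height} holds for large $j$. The measure
\[
\beta_j=\Hm\res(\partial^*E_j\setminus K_j)
\]
has mass $o(\e_j)$.

\emph{Step 1. The set $Y_j$ is negligible.} Let $Z_j=Y_j\cap\{|x'|<3/4\}$. We claim that
\begin{equation}\label{negligible}
m_j:=\Hm(Z_j)=o(\e_j).
\end{equation}
Put $\sigma_j=\gamma_j-\beta_j$ and $\mu_j=(|\nabla u_j|^2+\kappa_j)\,dx+\gamma_j+\beta_j$. For $p\leq n-1$ and $q\leq n$, define
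\[
(\Theta_j)_{pq}=(S_j)_{pq}-(\nu_n\delta_{pq}-\nu_p\delta_{nq})\,\Hm\res\partial^*E_j .
\]
By the Gauss--Green formula, $\int_{\partial^*E_j}(\nu_n\partial_p\varphi-\nu_p\partial_n\varphi)\,d\Hm=0$ for test functions $\varphi$. So $\dv\Theta_j=0$. On $K_j\cap\partial^*E_j$, the density of $(\Theta_j)_{pq}$ is
\[
(1-\nu_n)\delta_{pq}-\nu_p\nu_q\quad(q<n),\qquad\nu_p(1-\nu_n)\quad(q=n).
\]
Hence $|\Theta_j|\leq C\mu_j$. For a unit vector $\xi\in\R^{n-1}$, identified with $(\xi,0)$, we have
\begin{equation}\label{positive}
\xi\cdot\Theta_j\xi+(S_j)_{nn}\geq\sigma_j+(T_j+R_j):(\xi\otimes\xi+e_n\otimes e_n)\,dx .
\end{equation}
Indeed, on $K_j\cap\partial^*E_j$ the density of the left side is $(1-\nu_n)+1-\nu_n^2-(\nu\cdot\xi)^2\geq1-\nu_n$. On $K_j\setminus\partial^*E_j$ it is at least $1$, and on $\partial^*E_j\setminus K_j$ it equals $(1-\nu_n)-1$.

Suppose that \eqref{negligible} fails. By \eqref{bad}, $\Hm(Z_j)\to0$, and $\sigma_j(Z_j)\geq c\,\e_j$ along a subsequence. Apply Proposition \ref{zoom}. For the rest of this step we work with the rescaled solutions and sets in $Q_0$. We will show that
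\begin{equation}\label{normal}
\hat\e_j^{-1}(S_j)_{nn}\to0\quad\text{as distributions in }Q_0 .
\end{equation}

Lemma \ref{sheet} applies in $Q_0$ with $\hat\e_j$. Denote the resulting objects by $\hat z_j$, $\hat z$ and $\hat h$. By property (a), $|\pi(W_j)|\to0$, and the integral of $|g_j|^2$ outside $\pi(W_j)$ is at most $4\gamma_j(Q_0\setminus W_j)=o(\hat\e_j)$. Thus $\hat h=0$, and
\[
\int_{K_j\cap U_0}|x_n-\hat z_j|^2\,d\Hm=o(\hat\e_j)
\]
for every compact $U_0\subset Q_0$. For $\varphi\in C^1_c(Q_0)$, the choice $X=(x_n-\hat z_j)\varphi\,e_n$ in \eqref{stress} gives
\begin{multline*}
\Big|\int\varphi\,d(S_j)_{nn}\Big|\leq\int_{K_j}|x_n-\hat z_j|\,|\Pi e_n|\,|\nabla\varphi|\,d\Hm\\
+C\int|x_n-\hat z_j|\,(|\nabla u_j|^2+\kappa_j)\,|\nabla\varphi| .
\end{multline*}
Since $\int_{K_j\cap Q_0}|\Pi e_n|^2\,d\Hm\leq2\gamma_j(Q_0)\leq2\hat\e_j$, the first integral is $o(\hat\e_j)$ by the Cauchy--Schwarz inequality. In the second, for any $\eta>0$, the layer $|x_n-\hat z|<\eta$ contributes at most $C_\varphi\eta\hat\e_j$ for large $j$. The rest contributes $o(\hat\e_j)$, by Lemmas \ref{sheet}(i) and \ref{sign}. This proves \eqref{normal}.

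The matrix $\Theta_0$ has $n-1$ rows and rank at most $n-2$. So $\xi\cdot\Theta_0\xi=0$ for some unit $\xi\in\R^{n-1}$. Divide \eqref{positive} by $\hat\e_j$ and pass to the limit, using \eqref{normal} and Lemma \ref{sign}. We get $0\geq s\mu_0$, a contradiction. This proves \eqref{negligible}.

\emph{Step 2. The Dirichlet energy.} We return to $\Cy_1$ and show that \eqref{bulkdecay} holds. In cases (D) and (T) this is Lemma \ref{bulk}(i).

In case (N) we use $c_j^\pm$, $V_j$, $w_j$ and $G_j$ from the proof of Lemma \ref{columns}. Choose $t_j\to\infty$ with $t_j=o(V_j)$ and $t_j^2m_j=o(\e_j)$. Note that $|\{N_j\geq2\}\cap B'_{3/4}|\leq m_j$. By \eqref{slice}, inside $\Cy_{3/4}$,
\[
|\{w_j>t_j\}|+\Hm\big(J_{w_j}\cap\{w_j^+>t_j\}\big)\leq Cm_j+C\,|\{G_j>t_j\}|=o(\e_j).
\]
So Lemma \ref{tail} gives
\begin{equation}\label{flattail}
\int_{\Cy_{1/2}\cap\{w_j\geq2t_j\}}|\nabla u_j|^2=o(\e_j).
\end{equation}

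Let $\Cy^\pm=\Cy_1\cap\{\pm x_n>0\}$, and let $f_\infty$ be the weak$^*$ limit of $f_j/\sqrt{\e_j}$. By Lemma \ref{sheet}(i) and \eqref{grad}, $(u_j-c_j^\pm)/\sqrt{\e_j}$ converges locally uniformly in $\Cy^\pm$ to some $v^\pm\in H^1(\Cy^\pm)$, and $\nabla u_j/\sqrt{\e_j}\rightharpoonup\nabla v^\pm$ in $L^2(\Cy^\pm)$. Let $\chi_j$ equal $1$ on $[-2t_j,2t_j]$, vanish outside $[-4t_j,4t_j]$, and be affine in between. Put
\[
v_j^\pm=\e_j^{-1/2}(u_j-c_j^\pm)\,\chi_j(u_j-c_j^\pm).
\]
Then $|v_j^\pm|\leq\e_j^{-1/2}\min\{w_j,4t_j\}$. By \eqref{slice}, for $\eta>0$,
\[
\int_{\Cy_{1/2}\cap\{|x_n|<\eta\}}|v_j^\pm|^2\leq\e_j^{-1}\Big(2\eta\int G_j^2+16t_j^2m_j\Big)\leq C\eta+o(1).
\]
Therefore $v_j^\pm\to v^\pm\chi_{\Cy^\pm}$ in $L^2(\Cy_{1/2})$. Also $\chi_j(u_j-c_j^\pm)\to\chi_{\Cy^\pm}$ a.e.

Let $\varphi\in C^1_c(\Cy_{1/2})$. Test the equation with $\varphi\chi_j(u_j-c_j^\pm)$ and divide by $\sqrt{\e_j}$. The term containing $\chi_j'$ is then $O(\sqrt{\e_j})$, so
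\[
\int_{\Cy^\pm}\nabla v^\pm\cdot\nabla\varphi=\int_{\Cy^\pm}f_\infty\varphi .
\]
This is a Neumann problem, and even reflection gives $|\nabla v^\pm|\leq C$ in $B_{1/4}\cap\Cy^\pm$. Next test with $\varphi(v_j^++v_j^-)$. The gradient of $v_j^++v_j^-$ equals $\nabla u_j/\sqrt{\e_j}$ on $\{w_j<2t_j\}$, and is bounded by $C|\nabla u_j|/\sqrt{\e_j}$ elsewhere. By \eqref{flattail},
\[
\e_j^{-1}\int\varphi|\nabla u_j|^2\to\sum_\pm\int_{\Cy^\pm}\big(f_\infty\varphi v^\pm-v^\pm\nabla v^\pm\cdot\nabla\varphi\big)=\sum_\pm\int_{\Cy^\pm}\varphi|\nabla v^\pm|^2 .
\]
This proves \eqref{bulkdecay}.

\emph{Step 3. The area.} Let $h$ and $z_j\to0$ be given by Lemma \ref{sheet} in $\Cy_1$. Then $\|h\|_{H^1}\leq C$. For $\varphi\in C_c^1(B_1')$, test \eqref{stress} with $\varphi(x')e_n$, multiplied by a cutoff in $x_n$ that equals $1$ for $|x_n|\leq1/4$. This gives $\int_{K_j}\nu_n\nu'\cdot\nabla\varphi\,d\Hm=O(\e_j)$. Both $\Hm(K_j\triangle\Gamma_j)$ and $\int_{\Gamma_j}(1-\nu_n)\,d\Hm$ are $O(\e_j)$ in $\Cy_1$. Hence
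\[
\int g_j\cdot\nabla\varphi=-\int_{\Gamma_j}\nu'\cdot\nabla\varphi\,d\Hm=O(\e_j),
\]
and $h$ is harmonic. Put
\[
\ell_j(x)=x_n-z_j-\sqrt{\e_j}\,\big(h(0)+\nabla h(0)\cdot x'\big),\qquad\tilde e_j=\nabla\ell_j/|\nabla\ell_j| .
\]
Then $|\tilde e_j-e_n|^2\leq C_0\e_j$. For any $\tau<1/32$, Lemma \ref{sheet}(iii) gives
\[
\int_{K_j\cap B_{4\tau}}\ell_j^2\,d\Hm\leq C\tau^{n+3}\e_j+o(\e_j).
\]

Let $\varphi\in C^1_c(B_{4\tau})$ equal $1$ on $B_{2\tau}$, with $|\nabla\varphi|\leq1/\tau$, and take $X=\varphi^2\ell_j\nabla\ell_j$. For large $j$ we have $|\nabla X|\leq C$ and
\[
\Pi:\nabla X\geq\tfrac12\varphi^2|\Pi\nabla\ell_j|^2-2\ell_j^2|\nabla\varphi|^2 .
\]
From \eqref{stress} and Step 2 we obtain
\[
\int_{K_j\cap B_{2\tau}}|\Pi\tilde e_j|^2\,d\Hm\leq C\tau^n\e_j+o(\e_j).
\]
Write $\tilde\Cy=\Cy_\tau(0,\tilde e_j)\subset B_{2\tau}$. By slicing, $\int_{\partial^*E_j\cap\tilde\Cy}\nu\cdot\tilde e_j\,d\Hm\leq\omega_{n-1}\tau^{n-1}$. On $\Gamma_j$ we have $\nu\cdot\tilde e_j>0$, so $1-\nu\cdot\tilde e_j\leq|\Pi\tilde e_j|^2$. Therefore
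\[
\Hm(K_j\cap\tilde\Cy)\leq\omega_{n-1}\tau^{n-1}+\int_{K_j\cap B_{2\tau}}|\Pi\tilde e_j|^2\,d\Hm+3m_j+2\beta_j(\Cy_1).
\]
Together with Steps 1 and 2, this yields
\[
\Phi_j(0,\tau,\tilde e_j)\leq C\tau\e_j+o(\e_j).
\]

Fix $\tau$ with $C\tau<\tau^{1/2}$. Then for large $j$ the excess decays as claimed, and $\tilde\Cy$ satisfies (F2). Lemma \ref{sheet}(i) gives (F1), and also (F3) in cases (D) and (T). In case (N), $u_j(\pm\tau\tilde e_j/2)-c_j^\pm\to0$ by \eqref{grad}. So the new jump is $V_j-o(1)\geq\sqrt\tau/\delta_j$.
\end{proof}

\begin{theorem}\label{eps}
There is $\delta_1>0$ such that, if $\Cy_r(x,e)$ is $\delta_1$-flat, then $\overline K$ is a $C^{1,1/4}$ hypersurface in a neighborhood of $x$.
\end{theorem}

\begin{proof}
We may assume that the cylinder is $\Cy_1$. Let $y\in\overline K\cap\Cy_{1/32}$. By \eqref{count},
\[
\Hm\big(K\cap\Cy_{1/4}(y,e_n)\big)\leq\Hm(K\cap\Cy_1)-\int_{B'_1\setminus B'_{1/4}(y')}N\leq4^{1-n}\omega_{n-1}+C\delta_1 .
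\]
With \eqref{height} and \eqref{grad}, this shows that $\Cy_{1/4}(y,e_n)$ is $C\delta_1$-flat. Put $r_k=\tau^k/4$. Iterating Proposition \ref{decay}, we find unit vectors $e^k(y)$ such that $\Cy_{r_k}(y,e^k(y))$ is $C\delta_1$-flat and
\begin{equation}\label{iterate}
\Phi(y,r_k,e^k(y))\leq C\delta_1r_k^{1/2},\qquad|e^k(y)-e_n|\leq C\sqrt{\delta_1}.
\end{equation}

Let $\bar y\neq y$ be another point of $\overline K\cap\Cy_{1/32}$, and choose $k$ with $r_{k+1}\leq2|\bar y-y|<r_k$. By \eqref{height}, $|(\bar y-y)\cdot e^k(y)|\leq|\bar y-y|/50$. So for small $\delta_1$, the set $\overline K\cap\Cy_{1/32}$ lies in the graph of a $1$-Lipschitz function $\psi$.

Its projection contains $B'_{1/64}$. Otherwise there is an open ball in $B'_{1/32}$ with no point of $\overline K\cap\Cy_1$ above it, and a point $y\in\overline K\cap\Cy_{1/32}$ above its boundary. For large $k$, a fixed fraction of the columns of $\Cy_{r_k}(y,e^k(y))$ then misses $K$. For small $\delta_1$ this contradicts \eqref{count}.

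Finally, $\Hm(\overline K\setminus K)=0$. So \eqref{count} and \eqref{iterate} show that the upward normal of the graph satisfies
\[
\int_{\overline K\cap B_{r_k}(y)}|\nu-e^k(y)|^2\,d\Hm\leq Cr_k^{n-1+1/2}
\]
for $y\in\overline K$ near $0$ and $k\geq1$. By Campanato's criterion, $\nabla\psi\in C^{1/4}$ near $0$.
\end{proof}

\section{Analyticity of the free boundary}\label{analytic}

\begin{theorem}\label{partial}
For any solution, $\overline K$ is a $C^{1,1/4}$ hypersurface near every point of $K$ in cases (D) and (T), and near $\Hm$-almost every point of $K$ in case (N).
\end{theorem}

\begin{proof}
Consider $x\in K$ where $K$ has an approximate tangent plane, with normal $e$, and where $r^{1-n}\int_{B_r(x)}|\nabla u|^2\to0$. This holds $\Hm$-a.e.\ on $K$. In cases (D) and (T) it holds everywhere on $K$, by De Giorgi's structure theorem and Corollary \ref{reduced}.

Then $\Phi(x,r,e)\to0$. By Theorem \ref{density}, $\overline K\cap\Cy_r(x,e)$ lies within $o(r)$ of the tangent plane. So (F1) and (F2) hold for small $r$. In cases (D) and (T), (F3) holds because the blow-up of $A$ is a half space. In case (N), \eqref{grad} shows that $u(x\pm re/2)$ converge to the two traces of $u$ at $x$. These are different, so (F3) holds for small $r$. Now apply Theorem \ref{eps}.
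\end{proof}

The last step is classical. We follow the method of \cite{KNS,KLM}.

\begin{lemma}\label{smooth}
Assume that $f=0$, that $R=-\lambda\chi_A\mathrm{Id}$ in cases (D) and (T), and that $R=0$ in case (N). Then $\overline K$ is analytic wherever it is a $C^{1,1/4}$ hypersurface.
\end{lemma}

\begin{proof}
Write $\overline K$ locally as the graph of $\psi$, with $\psi(0)=0$ and $\nabla\psi(0)=0$. The function $u$ is harmonic on both sides. As $\Hm(\overline K\setminus K)=0$, it satisfies weakly the homogeneous Dirichlet, transmission or Neumann condition on the graph. By the Schauder estimates for equations in divergence form, $u$ is $C^{1,1/4}$ up to the graph from each side. The tensor $T$ is divergence free off the graph. Let $T^\pm$ be its traces from above and below. The boundary conditions make $(T^--T^+)\nu$ normal to the graph, and \eqref{stress} gives weakly
\begin{equation}\label{curvature}
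\dv\frac{\nabla\psi}{\sqrt{1+|\nabla\psi|^2}}=\nu\cdot(T^--T^+)\nu+\text{const}.
\end{equation}
So $\psi\in C^{2,1/4}$. By iteration, $\psi$ is smooth and $u$ is smooth up to the graph from each side.

Let $\Psi$ be harmonic in a small half ball in $\{y_n>0\}$, with $\Psi=\psi$ on its flat part. Subtracting a multiple of $y_n$, we arrange that $\nabla\Psi(0)=0$. Put $v^\pm(y)=u(y',\Psi(y)\pm y_n)$. Near $0$, the triple $(\Psi,v^+,v^-)$ solves an analytic second order system with three analytic boundary conditions, namely \eqref{curvature} and the two conditions on $u$.

The principal part of the linearized system at $0$ is
\[
\Delta\dot\Psi=0,\qquad\Delta\dot v^\pm-b^\pm\Delta\dot\Psi=0,
\]
with constants $b^\pm$, and that of \eqref{curvature} is $\Delta_{y'}\dot\Psi=0$. Consider a bounded solution of this linear boundary problem that depends on $y'$ through $e^{i\xi\cdot y'}$, with $\xi\neq0$. It has $\dot\Psi=0$. Then $\dot v^\pm$ solve the flat Dirichlet, transmission or Neumann problem, and so vanish too. Thus the system is elliptic and satisfies the complementing condition. By Morrey's theorem \cite[Theorem 6.8.2]{Mor}, smooth solutions of such analytic problems are analytic up to the boundary. Hence $\psi$ is analytic.
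\end{proof}

Theorems \ref{mainD} and \ref{mainT}, and parts (2) and (3) of Theorem \ref{mainN}, now follow from Theorem \ref{density}, Theorem \ref{partial} and Lemma \ref{smooth}. Part (1) of Theorem \ref{mainN} is Corollary \ref{area}, applied with $\kappa=1$ after rescaling the ball to $B_1$.

\end{document}
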